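# Murphy's law for smooth space curves, up to nilpotents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every singularity of finite type over $\mathbb Z$ occurs, up to smooth factors and a nilpotent thickening, on the Hilbert scheme of smooth connected curves in $\mathbb P^3$. Hence the reduced Hilbert scheme of smooth space curves has every reduced singularity type, and for every prime $p$ some smooth curve in $\mathbb P^3_{\overline{\mathbb F}_p}$ has no embedded lifting to characteristic zero. The same universality holds on every smooth projective threefold with $H^1(\mathcal O)=0$. On every smooth projective variety of dimension at least four with $H^1(\mathcal O)=0$, it holds with no thickening.

## 1. Introduction

### Known results

Mumford [Mu] found a generically non-reduced component of the Hilbert scheme of smooth curves in $\mathbb P^3$. Many more are now known; see [KO, Da] and their references, and [MN] for other threefolds. For curves in $\mathbb P^r$ with $r\ge4$, explicit non-reduced components were constructed by Ciliberto–Lopez–Miranda [CLM], Choi–Iliev–Kim [CIK] and Nasu [Na].

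The question behind these examples is which singularities can occur. Vakil [Va] proved *Murphy's law* for smooth curves in projective space: every singularity of finite type over $\mathbb Z$ occurs up to smooth equivalence. In that statement the ambient space depends on the singularity. He also proved the law for surfaces in $\mathbb P^4$ and smooth surfaces in $\mathbb P^5$, and asked whether it holds for curves in $\mathbb P^3$ [Va, §2].

A related problem is whether space curves lift from characteristic $p$; see Ellia–Hartshorne [EH, §3]. To my knowledge, no universality theorem for space curves was known, and no non-liftable smooth curve in $\mathbb P^3$.

### New results

Let $k$ be an algebraically closed field. Let $\Lambda$ be either $k$ or, in positive characteristic, the Witt ring $W(k)$. Let $\mathcal X$ be a smooth projective $\Lambda$-scheme whose closed fibre $X$ is connected and satisfies
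$$n=\dim X\ge3,\qquad H^1(X,\mathcal O_X)=0.$$
For a closed subscheme $Z\subset X$, let $R_Z$ be the completed local ring of $\operatorname{Hilb}(\mathcal X/\Lambda)$ at $[Z]$.

**Theorem A.** *Let $Y$ be a scheme of finite type over $\mathbb Z$, let $y\in Y(k)$, and let $\widehat{\mathcal O}_y$ be the completed local ring of $Y_\Lambda$ at $y$. There are a smooth connected curve $C\subset X$ and a surjection of $\Lambda$-algebras*
$$R_C[[u_1,\dots,u_a]]\longrightarrow\widehat{\mathcal O}_y[[v_1,\dots,v_b]]$$
*whose kernel is nilpotent if $n=3$, and zero if $n\ge4$. The curve can be chosen to lie on no hypersurface section of $X$ of a prescribed degree.*

**Corollary B.** *Let $\mathcal H_r$ be the Hilbert scheme over $\mathbb Z$ of smooth connected non-degenerate curves in $\mathbb P^r$.*

1. *Every reduced singularity of finite type over $\mathbb Z$ occurs on $(\mathcal H_3)_{\rm red}$, up to smooth equivalence.*
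2. *For every prime $p$ and every $e\ge1$, some smooth connected curve in $\mathbb P^3_{\overline{\mathbb F}_p}$ has an embedded lifting to $W_e(\overline{\mathbb F}_p)$, but none to any local domain of characteristic zero.*
3. *For each fixed $r\ge4$, the scheme $\mathcal H_r$ satisfies Murphy's law.*
4. *For each fixed $r\ge3$, the scheme $\mathcal H_{r,\mathbb C}$ has components whose generic local rings have arbitrarily large order of nilpotency.*
5. *Every reduced complex singularity defined over $\mathbb Z$ occurs, formally and up to smooth factors, on the reduced Hodge locus of a curve class on a smooth surface in $\mathbb P^3$.*

Thus Vakil's question has a positive answer up to nilpotents. I do not know whether the thickening can be removed for $\mathbb P^3$. It cannot be removed from Theorem A as stated, because the exact law fails on Calabi–Yau threefolds (Proposition 7.1). The main new case is $n=3$. Part 3 of the corollary is close to Vakil's results on surfaces.

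### The idea

In $\mathbb P^3$, start with a configuration of points and planes whose deformation space has the given singularity. Draw a smooth curve in each plane, with rapidly increasing degrees, so that seven curves pass through each marked point.

The degrees prevent the components from merging in any deformation over a discrete valuation ring. Flatness then preserves the total $\delta$-invariant near each marked point. A general sevenfold point has $\delta=11$, and we show that its branches can keep this value only by staying concurrent. So the reducible curve remembers the configuration. Finally, we replace it by a smooth curve without changing the singularity type of its deformation space.

## 2. Conventions and hypersurface sections

Deformation functors are defined on Artin local $\Lambda$-algebras $A$ with residue field $k$. We write $H_Z$ for the local Hilbert functor of $Z\subset X$, and $\operatorname{Def}_F$ for the deformation functor of a coherent sheaf $F$.

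All functors below have hulls, by Schlessinger's criterion. We write $\sim$ for the equivalence relation generated by smooth morphisms. Equivalent functors have hulls that become isomorphic after adjoining power series variables.

We often use the following fact. A map of $A$-flat coherent sheaves that is injective on the closed fibre is injective, and its cokernel is flat.

Fix a very ample $\mathcal O(1)$ on $\mathcal X$ with
$$H^1(\mathcal O_X(1))=H^1(\mathcal O_X(-1))=H^2(\mathcal O_X(-1))=0 .$$
On $\mathbb P^n$ we take the usual one. Put $V=H^0(\mathcal O_X(1))$ and $\nu=\dim V$. The module $V_A=H^0(\mathcal O_{X_A}(1))$ is free of rank $\nu$.

For a divisor $D=\{s=0\}$ with $s\in V$, we have $H^1(\mathcal O_D)=0$ and $H^0(\mathcal O_D(1))=V/ks$. Since line bundles on $X$ deform in at most one way, the map from lifts of $s$ to $H_D$ is smooth.

The next lemma is of a standard kind; compare [FP, Va].

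**Lemma 2.1.** *Let $Z\subset X$ be a connected reduced Cohen–Macaulay subscheme of codimension one or two, with $H^1(\mathcal O_Z)=0$. Fix an integer $t$. Put $Z_0=Z$ and*
$$Z_i=Z_{i-1}\cap\{f_i=0\},\qquad f_i\in H^0(\mathcal O_X(a_i)),\quad 1\le i\le c.$$
*Suppose that the dimension drops at each step, and that $Z'=Z_c$ is smooth of positive dimension. Suppose that each $a_i$ is sufficiently large in terms of the preceding choices. Then:*

1. *$Z'$ is connected, and $H^1(\mathcal O_{Z'})=0$ if $\dim Z'\ge2$;*
2. *$H^0(\mathcal O_Z(t))\to H^0(\mathcal O_{Z'}(t))$ is bijective;*
3. *the intersection map $H_Z\times\prod_i\{\text{lifts of }f_i\}\to H_{Z'}$ is smooth.*

*Proof.* We first show that the normal sheaf $N_Z$ is a maximal Cohen–Macaulay $\mathcal O_Z$-module. This is clear in codimension one. In codimension two, take a local free resolution $0\to P\to E\to I_Z\to0$. Applying $\mathcal Hom(I_Z,-)$ to $0\to I_Z\to\mathcal O\to\mathcal O_Z\to0$ gives $N_Z\cong\mathcal Ext^1(I_Z,I_Z)$. Since $\mathcal Hom(I_Z,I_Z)=\mathcal O$, we obtain a free resolution
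$$0\to\mathcal Hom(E,P)\to(\mathcal End\,P\oplus\mathcal End\,E)/\mathcal O\to\mathcal Hom(P,E)\to N_Z\to0 .$$
It has length two, as required.

If $G$ is maximal Cohen–Macaulay on $Z_{i-1}$, then $H^q(G(-a_i))=0$ for $q<\dim Z_{i-1}$ and $a_i\gg0$. So restriction to $Z_i$ is bijective on $H^0(G)$ and injective on $H^1(G)$. It is bijective on $H^1(G)$ if $\dim Z_i\ge2$.

Apply this to the restrictions of $\mathcal O$, $\mathcal O(t)$, $\mathcal O(a_1),\dots,\mathcal O(a_{i-1})$ and $N_Z$. Parts 1 and 2 follow. Moreover, all the maps
$$H^0(\mathcal O_X(a_i))\to H^0(\mathcal O_{Z_{i-1}}(a_i))\to H^0(\mathcal O_{Z_i}(a_i))\to H^0(\mathcal O_{Z'}(a_i))$$
are surjective, the middle one because $H^1(\mathcal O_{Z_{i-1}})=0$.

The scheme $Z$ is smooth along $Z'$, and
$$N_{Z'}=N_Z|_{Z'}\oplus\bigoplus_i\mathcal O_{Z'}(a_i).$$
Hence the map in part 3 is surjective on tangent spaces.

Deformations of $Z$ lift locally, in codimension two by the Hilbert–Burch theorem. Their obstructions therefore lie in $H^1(N_Z)$ [Ha, §§6, 8]. The $f_i$ lift without obstruction. The map on obstruction spaces is the injection $H^1(N_Z)\to H^1(N_Z|_{Z'})\subset H^1(N_{Z'})$. This proves smoothness. ∎

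## 3. From sheaves to smooth curves

**Lemma 3.1.** *If $Z\subset X$ has codimension at least two, then $H_Z\cong\operatorname{Def}_{I_Z}$.*

*Proof.* This is well known. A flat deformation $I_A$ of $I_Z$ has a determinant, which is trivial because $H^1(\mathcal O_X)=0$. Off $Z$ we get an isomorphism $I_A\cong\mathcal O_{X_A}$. By depth, it extends to a map $I_A\to\mathcal O_{X_A}$. After scaling, this map lifts the inclusion of $I_Z$, so it defines a flat deformation of $Z$. It is unique up to a unit of $A$, since $\operatorname{Hom}(I_A,\mathcal O_{X_A})=A$. ∎

The constructions in the next proof come from liaison theory [Ra]. For related comparisons of deformation functors on $\mathbb P^3$, see [MDP, Kp].

**Proposition 3.2.** *Let $F$ be a coherent sheaf on $X$ with trivial determinant, and let $t\ge1$. There is a smooth connected curve $C\subset X$ with $H_C\sim\operatorname{Def}_F$ and $H^0(I_C(t))=0$.*

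*Proof. Step 1: passing to a vector bundle.* For $m\gg0$ choose an exact sequence
$$0\to F'\to P\to F\to0,\qquad P=\mathcal O(-m)^{\oplus l}.$$
Then $\operatorname{Ext}^1(P,F)=0$. Also $\operatorname{Ext}^2(F,P)=0$, because it is dual to a sum of copies of $H^{n-2}(F\otimes\omega_X(m))$ and $n\ge3$. Since $\operatorname{Ext}^1(P,P)=0$, it follows that $\operatorname{Ext}^1(F',P)=0$.

Consider the functor of flat quotients $P_A\to F_A$ deforming $P\to F$. It is smooth over $\operatorname{Def}_F$, since the obstruction to lifting the quotient map lies in $\operatorname{Ext}^1(P,F)$. It is smooth over $\operatorname{Def}_{F'}$, since the obstruction to lifting the inclusion lies in $\operatorname{Ext}^1(F',P)$. Thus $\operatorname{Def}_F\sim\operatorname{Def}_{F'}$.

After $n$ such steps we obtain a vector bundle $E$ with $\operatorname{Def}_E\sim\operatorname{Def}_F$. Its determinant is a power of $\mathcal O(1)$. By using redundant generators, we may assume that its rank $\rho$ is at least two.

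*Step 2: passing to codimension two.* For a new $m\gg0$, let $P=\mathcal O(-m)^{\oplus(\rho-1)}$ and take a general map $\varphi:P\to E$. The sections of $E(m)$ generate all 1-jets, so Bertini's theorem for degeneracy loci applies in every characteristic [Kl]. It gives an exact sequence
$$0\to P\xrightarrow{\varphi}E\to I_Z(c)\to0 .$$
Here $Z$ is empty or Cohen–Macaulay of codimension two, and its singular locus has codimension at least six in $X$.

As $m\to\infty$ we have $c\to\infty$. So for $m\gg0$ the sequence gives
$$H^0(I_Z(t))=0,\qquad H^q(I_Z)=0\quad(q\le n-2).$$
Thus $Z$ is nonempty and connected, and $H^1(\mathcal O_Z)=0$ if $n\ge4$.

Consider the functor of pairs $(E_A,\varphi_A)$. It is smooth over $\operatorname{Def}_E$, because $H^1(E(m))=0$. Taking cokernels maps it to $\operatorname{Def}_{I_Z(c)}$. Given a lifting of the cokernel, the obstruction to lifting the extension class lies in the middle term of the exact sequence
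$$\operatorname{Ext}^1(P,P)\to\operatorname{Ext}^2(I_Z(c),P)\to\operatorname{Ext}^2(E,P).$$
The left term is zero. The right term is a sum of copies of $H^2(E^\vee(-m))$, which vanishes because $n\ge3$. So this map is smooth too. By Lemma 3.1, $H_Z\sim\operatorname{Def}_F$.

*Step 3.* If $n=3$, take $C=Z$. Otherwise cut $Z$ by $n-3$ general hypersurfaces of rapidly increasing degrees. The result misses the singular locus of $Z$ and is a smooth curve. Apply Lemma 2.1. ∎

## 4. Configurations of points and divisors

A *configuration* on $X$ consists of:

- finitely many distinct smooth divisors $D_j=\{s_j=0\}$, with $s_j\in V$;
- finitely many distinct points $x_\alpha\in X$;
- for each $\alpha$, a set $J_\alpha$ of seven indices, such that the divisors $D_j$ with $j\in J_\alpha$ pass through $x_\alpha$ and have distinct tangent hyperplanes there.

Other divisors are allowed to pass through $x_\alpha$. The *incidence functor* $\operatorname{Inc}$ assigns to $A$ the set of lifts $s_{j,A}\in V_A$ and $x_{\alpha,A}\in\mathcal X(A)$ such that
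$$s_{j,A}(x_{\alpha,A})=0\qquad\text{for all }\alpha\text{ and all }j\in J_\alpha .$$

We use the scheme-theoretic Mnëv–Sturmfels theorem of Lee and Vakil [LV, main theorem and §2]. An *incidence scheme* over $\mathbb Z$ parametrizes distinct marked points $p_j$ and distinct marked lines in $\mathbb P^2$, with prescribed incidences and non-incidences. The points $p_1,\dots,p_4$ are the standard frame, and any two marked lines meet in a marked point.

The theorem says that every point of a finite type $\mathbb Z$-scheme $Y$ lies in the image of a smooth morphism $M\to Y$, with $M$ an incidence scheme. In their construction the lines joining $p_1,\dots,p_4$ are marked.

**Proposition 4.1.** *For every $(Y,y)$ as in Theorem A, there is a configuration on $X$ with $\operatorname{Inc}\sim\operatorname{Spf}\widehat{\mathcal O}_y$.*

*Proof.* Lift $y$ to a $k$-point of an incidence scheme $M$ as above, and let $\widehat M$ be its local functor. A marked point on no marked line contributes only a smooth factor, so we discard such points.

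Choose a general linear injection $\iota:k^3\to V$. Let $s_j$ be the image of a vector representing $p_j$. By Bertini, the $D_j$ are smooth. Also, each marked line $\ell$ gives a pencil whose base locus $\Gamma_\ell$ is smooth of codimension two.

Let $\operatorname{Conf}(A)$ be the set of lifts $(s_{j,A})$ such that, for each $\ell$, the $s_{j,A}$ with $p_j\in\ell$ span a direct summand of rank two. Each marked line meets the triangle $p_1p_2p_3$ in at least two distinct marked points. Hence all the $s_{j,A}$ lie in the span of $s_{1,A},s_{2,A},s_{3,A}$.

It follows that a point of $\operatorname{Conf}(A)$ amounts to a point of $\widehat M(A)$, a lift of the projective linear embedding $\mathbb P(\iota)$, and a choice of representing vectors. So $\operatorname{Conf}\sim\widehat M$.

By the Koszul complex and $H^1(\mathcal O(-1))=0$, the only sections in $V$ vanishing on $\Gamma_\ell$ are those of the pencil. For each $\ell$ and each triple of marked points on $\ell$, choose $\nu-2$ points $x_\alpha\in\Gamma_\ell$ imposing independent conditions on $V$. For these $\alpha$, let $J_\alpha$ be the set of three indices of the triple. Since $\dim\Gamma_\ell\ge1$, we can choose all the points distinct.

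Consider a deformation preserving these incidences. For each triple, evaluation at its $\nu-2$ points is a surjection $V_A\to A^{\nu-2}$. Its kernel is a summand of rank two containing the three sections. So forgetting the points defines a map to $\operatorname{Conf}$. This map is smooth, because each point moves freely on a base locus $\Gamma_{\ell,A}$ that is smooth over $A$.

Finally, enlarge each $J_\alpha$ by four new general members of the same pencil, used for this $\alpha$ only. Each new section is subject to one linear condition, so it contributes a smooth factor. Distinct members of the pencil have distinct tangent hyperplanes along $\Gamma_\ell$. ∎

## 5. Threefolds

In this section $n=3$.

### 5.1. Seven branches through a point

Call a set of at most seven distinct points of $\mathbb P^2$ *general* if no three are collinear and no six lie on a conic. Define
$$\delta_r=\sum_{m\ge0}\max\left(0,\ r-\binom{m+2}{2}\right).$$
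The values we need are:

| $r$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|---|
| $\delta_r$ | 0 | 0 | 1 | 2 | 4 | 6 | 8 | 11 |

**Lemma 5.1.** *Let $A$ be any Artin local ring, for example a field. In a smooth threefold over $A$, let $C_1,\dots,C_r$ be smooth curves over $A$ through a section $x$, where $r\le7$. Suppose that their tangent directions at the closed point of $x$ are general. Then the stalk at $x$ of*
$$\operatorname{coker}\Big(\mathcal O\to\bigoplus_i\mathcal O_{C_i}\Big)$$
*is a free $A$-module of rank $\delta_r$.*

*Proof.* The stalk has finite length, so we may complete along $x$. The map becomes
$$A[[z_1,z_2,z_3]]\to\bigoplus_iA[[t_i]].$$
Its associated graded map in degree $m$ evaluates forms of degree $m$ at the $r$ tangent directions.

By generality, this evaluation has maximal rank over the residue field in every degree. Let $m_0$ be the least $m$ with $\binom{m+2}{2}\ge r$. The graded map is then split injective for $m<m_0$ and surjective for $m\ge m_0$.

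So $(z_1,z_2,z_3)^{m_0}$ maps onto $\bigoplus_i t_i^{m_0}A[[t_i]]$. The induced map of quotients is a split injection of finite free modules, with cokernel of rank $\delta_r$. ∎

The next lemma is the reason for using seven branches.

**Lemma 5.2.** *Let $I$ be a set with seven elements. Let $(I_z)$ be a finite family of subsets of $I$, each with at least two elements. Suppose that*
$$\sum_z\delta_{|I_z\cap J|}\le\delta_{|J|}\qquad\text{for all }J\subset I,$$
*with equality for $J=I$. Then some $I_z$ equals $I$.*

*Proof.* Suppose not. Call the $I_z$ *blocks*, and call two elements *adjacent* if they share a block.

The inequalities for $|J|=2$ show that two elements share at most one block. Those for $|J|=3$ show that three elements cannot be pairwise adjacent through three different blocks. Consequently:

$(*)$ An element outside a block is adjacent to at most one member of that block.

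Comparing $J=I$ with $J=I\smallsetminus\{i\}$ gives
$$\sum_{z:\ i\in I_z}\big(\delta_{|I_z|}-\delta_{|I_z|-1}\big)\ge11-8=3 .$$
Blocks of sizes $2,3,4,5,6$ contribute $1,1,2,2,2$ to this sum.

Suppose a block has size $r\in\{4,5,6\}$. Each of its members lies in another block, and so has a neighbour outside it. By $(*)$ we get $r\le7-r$, which is false. So all blocks have size at most three, and every element lies in at least three blocks.

If a block has size three, each of its members has at least two neighbours outside it. By $(*)$ we get $6\le4$, which is false.

The blocks are therefore the edges of a triangle-free graph on seven vertices, with 11 edges and all degrees at least three. Some vertex has at least four neighbours. Four of these are pairwise non-adjacent, so they lie on at least 12 edges. This is a contradiction. ∎

### 5.2. A reducible curve

Fix a configuration. For each $\alpha$, choose tangent directions $v_{\alpha j}\in\mathbb P(T_{x_\alpha}D_j)$, for $j\in J_\alpha$, that form a general set in $\mathbb P(T_{x_\alpha}X)$. This is possible because the seven lines $\mathbb P(T_{x_\alpha}D_j)$ are distinct. Choose the points one at a time, avoiding the other six lines and the lines and conics determined by earlier points.

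Order the divisors. We construct curves
$$C_j=D_j\cap\{f_j=0\},\qquad f_j\in H^0(\mathcal O_X(d_j)),$$
by induction. Put $e_j=\sum_{i<j}\deg C_i$. Take $d_j$ sufficiently large. Take $f_j$ general among the sections vanishing on the length two schemes $(x_\alpha,v_{\alpha j})$ with $j\in J_\alpha$. We can then ensure the following.

**(C1)** The curve $C_j$ is smooth and connected, and lies in no $D_i$ with $i\ne j$. It contains $x_\alpha$ exactly when $j\in J_\alpha$, and then has tangent direction $v_{\alpha j}$. It meets the earlier curves only at marked points.

**(C2)** We have $H^0(\mathcal O_{C_j}(1))=V/ks_j$. The map from lifts of $(s_j,f_j)$ to $H_{C_j}$ is smooth.

**(C3)** Every subscheme of $X$ of length at most $e_j$ imposes independent conditions on $H^0(\omega_X(d_j))$.

**(C4)** The marked points impose independent conditions on $H^0(\mathcal O_X(d_j))$.

Indeed, (C1) follows from Bertini's theorem, since $C_i\cap D_j$ is finite for $i<j$. Condition (C2) follows from Lemma 2.1. The other two hold for all large $d_j$.

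Let $Z=\bigcup_jC_j$, with its reduced structure. Let $\operatorname{ES}$ be the functor of deformations $(C_{j,A},x_{\alpha,A})$ such that $x_{\alpha,A}\subset C_{j,A}$ whenever $j\in J_\alpha$. It is a closed subfunctor of a product of local Hilbert functors, so it is prorepresented by a ring $R_{\rm ES}$.

**Lemma 5.3.** $\operatorname{ES}\sim\operatorname{Inc}$.

*Proof.* Consider lifts of all the $s_j$, $f_j$ and $x_\alpha$ such that $s_{j,A}$ and $f_{j,A}$ vanish at $x_{\alpha,A}$ for $j\in J_\alpha$. This functor is smooth over $\operatorname{ES}$ by (C2), and smooth over $\operatorname{Inc}$ by (C4). ∎

Given a point of $\operatorname{ES}(A)$, the cokernel of $\mathcal O_{X_A}\to\bigoplus_j\mathcal O_{C_{j,A}}$ is flat by Lemma 5.1. So the scheme-theoretic union of the $C_{j,A}$ is flat, and its formation commutes with base change. This defines a morphism $\operatorname{ES}\to H_Z$.

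This morphism is injective. The union determines each $C_{j,A}$ away from the marked points, and hence everywhere. It also determines $x_{\alpha,A}$, which is locally the intersection of two branches. We therefore get a surjection $R_Z\to R_{\rm ES}$.

**Theorem 5.4.** *The kernel of $R_Z\to R_{\rm ES}$ is nilpotent.*

*Proof.* An element of $R_Z$ is nilpotent if it is killed by every local homomorphism to a complete discrete valuation ring with residue field $k$. This follows by normalizing the quotients $R_Z/\mathfrak p$ of dimension one, since the punctured spectrum is Jacobson. So it suffices to show that every such homomorphism $R_Z\to B$ factors through $R_{\rm ES}$. We may replace $B$ by a finite extension.

Let $\pi$ be a uniformizer of $B$, and let $K$ be its fraction field. Let $\mathcal Z\subset X_B$ be the corresponding flat family. It is reduced, because its closed fibre is reduced.

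*Step 1: the components persist.* We show that $\mathcal Z=\bigcup_j\mathcal C_j$, where $\mathcal C_j$ is smooth over $B$ with closed fibre $C_j$.

At the generic point $\eta_j$ of $C_j$, the local ring of $\mathcal Z$ is a discrete valuation ring with uniformizer $\pi$. In particular, each $C_j$ lies on exactly one irreducible component of $\mathcal Z$.

Let $\mathcal G$ be a component, with generic fibre $\Gamma$. Its closed fibre is generically reduced and is supported on a union of some of the $C_i$. Let $j$ be the largest index that occurs. Then
$$\deg\Gamma\le\deg C_j+e_j. \tag{1}$$

We claim that some nonzero element of $V_K$ vanishes on $\Gamma$. Suppose not. As in the theory of limit linear series, put
$$L=\{s\in V_K:\ s|_{\mathcal G}\text{ is regular at }\eta_j\}\supset V_B .$$
The order of vanishing at $\eta_j$ defines a norm on $V_K$. Since $K$ is complete, its unit ball $L$ is a free $B$-module of rank $\nu$.

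Since $\pi$ is a uniformizer at $\eta_j$, restriction embeds $L/\pi L$ in the space of rational sections of $\mathcal O_{C_j}(1)$. The image contains the restriction of $V$. It therefore generates a line bundle $\mathcal O_{C_j}(1)(\Delta)$ with $\Delta$ effective, and
$$h^0(\mathcal O_{C_j}(1)(\Delta))\ge\nu. \tag{2}$$

A basis of $L$ defines a rational map $\mathcal G\dashrightarrow\mathbb P^{\nu-1}_B$. On $\Gamma$ it is the original embedding, up to a change of coordinates. So the closure of its image is flat over $B$, with fibres of degree $\deg\Gamma$.

The map is defined at $\eta_j$. Since $L\supset V_B$, it sends $C_j$ birationally onto a curve in the closed fibre, of degree $\deg C_j+\deg\Delta$. By (1), $\deg\Delta\le e_j$.

Adjunction gives $\omega_{C_j}(-1)=\omega_X(d_j)|_{C_j}$. By (C3), $\Delta$ imposes independent conditions on the sections of this bundle. Riemann–Roch and (C2) now give
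$$h^0(\mathcal O_{C_j}(1)(\Delta))=h^0(\mathcal O_{C_j}(1))=\nu-1 .$$
This contradicts (2) and proves the claim.

Hence some $s\in V_B\smallsetminus\pi V_B$ vanishes on $\mathcal G$. Its reduction vanishes on $C_j$, so by (C2) it is a multiple of $s_j$. By (C1), no other $C_i$ lies on $\mathcal G$.

The scheme $\{s=0\}$ is smooth over $B$, and $\mathcal G$ is a Cartier divisor on it. The closed fibre of $\mathcal G$ is thus a generically reduced Cartier divisor on $D_j$ supported on $C_j$. So it equals $C_j$. This completes Step 1.

*Step 2: the sevenfold points persist.* After a finite extension, all intersection points of the curves $\mathcal C_{j,K}$ are $K$-rational. Fix $\alpha$. Let $z$ run over the intersection points that specialize to $x_\alpha$, and put
$$I_z=\{j:\ z\in\mathcal C_{j,K}\}\subset J_\alpha .$$
The tangent directions of the branches at $z$ specialize to the $v_{\alpha j}$, so they are general.

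For $J\subset J_\alpha$, let $Q_J$ be the stalk at $x_\alpha$ of
$$\operatorname{coker}\Big(\mathcal O_{X_B}\to\bigoplus_{j\in J}\mathcal O_{\mathcal C_j}\Big).$$
The support of this cokernel is finite over the complete ring $B$, so $Q_J$ is a finite $B$-module. Lemma 5.1, applied over $K$ and over $k$, gives
$$\sum_z\delta_{|I_z\cap J|}=\dim_K(Q_J\otimes K)\le\dim_k(Q_J\otimes k)=\delta_{|J|}.$$

For $J=J_\alpha$, the module $Q_J$ is the stalk of the cokernel of $\mathcal O_{\mathcal Z}\to\bigoplus_j\mathcal O_{\mathcal C_j}$. This is a map of flat sheaves that is injective on the closed fibre. So $Q_J$ is flat, and equality holds.

By Lemma 5.2, some $z$ lies on all seven curves. Its closure is a section lifting $x_\alpha$ and lying on every $\mathcal C_j$ with $j\in J_\alpha$.

The $\mathcal C_j$ and these sections define a homomorphism $R_{\rm ES}\to B$. Modulo each power of $\pi$, the associated union is a flat closed subscheme of $\mathcal Z$ with the same closed fibre, so it equals $\mathcal Z$. Thus $R_Z\to B$ factors through $R_{\rm ES}$. ∎

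**Proof of Theorem A for $n=3$.** Choose a configuration by Proposition 4.1 and construct $Z$ as above. By Lemma 5.3, $R_{\rm ES}$ and $\widehat{\mathcal O}_y$ agree up to power series variables. By Lemma 3.1 and Proposition 3.2 applied to $I_Z$, there is a smooth connected curve $C$ such that $R_C$ and $R_Z$ agree up to power series variables. Theorem 5.4 gives the required surjection. ∎

**Example 5.5.** In $\mathbb P^3_{\overline{\mathbb F}_2}$, take the 15 planes and 15 points defined over $\mathbb F_2$. Each point lies on exactly seven planes, so this is a configuration. A lift to characteristic zero would keep the seven points of one plane coplanar. It would also keep collinear triples collinear, since each lies on two distinct planes. This would realize the Fano plane in characteristic zero, which is impossible.

So the resulting union of 15 plane curves does not lift, and neither does the smooth curve obtained from it by Proposition 3.2. This example does not use the Mnëv–Sturmfels theorem.

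## 6. Dimension at least four

Let $n\ge4$ and fix a configuration. Construct, one after another, smooth surfaces
$$S_j=D_j\cap\{f_{j,1}=\dots=f_{j,n-3}=0\}.$$
Here the $f_{j,i}$ have rapidly increasing degrees, and are general among the sections vanishing at the $x_\alpha$ with $j\in J_\alpha$.

Then $S_j$ contains no other marked point and lies in no other $D_i$. For $i<j$ the intersection $S_i\cap D_j$ is a curve, so $S_i\cap S_j$ is finite. By Lemma 2.1, $H^1(\mathcal O_{S_j})=0$, and the map from lifts of the equations of $S_j$ to $H_{S_j}$ is smooth.

Define
$$F=\bigoplus_j\mathcal O_{S_j},\qquad T=\bigoplus_\alpha\mathcal O_{x_\alpha},\qquad\mathcal K=\ker(F\to T),$$
where the map at $x_\alpha$ is the sum of the evaluations. The support of $\mathcal K$ has codimension at least two, so $\det\mathcal K$ is trivial.

**Proposition 6.1.** $\operatorname{Def}_{\mathcal K}\sim\operatorname{Inc}$.

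*Proof.* Let $G(A)$ be the set of the following data:

- a point of $\operatorname{Inc}(A)$;
- lifts of the $f_{j,i}$ vanishing at $x_{\alpha,A}$ for $j\in J_\alpha$;
- units $c_{\alpha j}\in1+\mathfrak m_A$ for $j\in J_\alpha$.

The map $G\to\operatorname{Inc}$ is smooth, because the degrees are large.

A point of $G(A)$ defines flat sheaves $F_A=\bigoplus\mathcal O_{S_{j,A}}$ and $T_A=\bigoplus\mathcal O_{x_{\alpha,A}}$. It also defines a surjection $F_A\to T_A$, whose components are $c_{\alpha j}$ times evaluation. The kernel $\mathcal K_A$ is a deformation of $\mathcal K$. We show that the resulting map $G\to\operatorname{Def}_{\mathcal K}$ is smooth.

Let $A'\to A$ be a small extension with kernel $(\varepsilon)\cong k$. Let $\mathcal K'$ be a flat lifting of $\mathcal K_A$. Let $i:U\hookrightarrow X$ be the complement of the finite set of points lying on two or more surfaces. This set includes the marked points. Put $F'=i_*(\mathcal K'|_U)$.

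The sheaves $F$ and $F_A$ have depth two at the removed points. So pushing forward from $U$ gives an exact sequence
$$0\to F\to F'\to F_A\xrightarrow{\ \partial\ }R^1i_*(F|_U).$$
The surfaces are disjoint on $U$, so this is a direct sum of sequences indexed by $j$. Write $F'=\bigoplus F'_j$ and $\partial=\bigoplus\partial_j$.

The map $\partial$ vanishes on $\mathcal K_A$, because $\mathcal K'\to\mathcal K_A$ is surjective. Away from the marked points, $\mathcal K_A=F_A$. Now let $\sigma$ be a germ of $\mathcal O_{S_{j,A}}$ at $x_\alpha$. Choose $l\in J_\alpha$ with $l\ne j$, and a germ $\tau$ of $\mathcal O_{S_{l,A}}$ such that $\sigma+\tau\in\mathcal K_A$. The $j$-th component of $\partial(\sigma+\tau)=0$ is $\partial_j\sigma=0$. Hence $\partial=0$.

So $F'$ is an extension of $F_A$ by $F$. Multiplication by $\varepsilon$ is the composite $F'\to F_A\to F\hookrightarrow F'$, as one checks on $U$. By the local flatness criterion, $F'$ is a flat lifting of $F_A$. The map $\mathcal K'\to F'$ is then injective, and its cokernel $T'$ is a flat lifting of $T_A$.

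Since $H^1(\mathcal O_{S_j})=0$, the generator $1$ of $\mathcal O_{S_{j,A}}$ lifts to $F'_j$. Thus $F'_j=\mathcal O_{S'_j}$ for a lifting $S'_j$ of $S_{j,A}$. In the same way, $T'=\bigoplus\mathcal O_{x'_\alpha}$.

For $j\in J_\alpha$, the component $\mathcal O_{S'_j}\to\mathcal O_{x'_\alpha}$ is surjective. So $x'_\alpha\subset S'_j$, and this component is evaluation times a unit lifting $c_{\alpha j}$. Finally, lift the given equations of $S_{j,A}$ to equations of $S'_j$. These data form a point of $G(A')$ that lifts the given point and induces $\mathcal K'$. ∎

**Proof of Theorem A for $n\ge4$.** Combine Propositions 4.1, 6.1 and 3.2. ∎

## 7. Consequences and sharpness

**Proof of Corollary B.**

*Parts 1 and 3.* Smooth morphisms are open, so it suffices to treat closed points of $Y$. Take $k=\overline{\mathbb F}_p$ and $\Lambda=W(k)$. By excellence, reduction commutes with completion and strict henselization. So Theorem A gives the required isomorphism of completed local rings, after multiplying by affine spaces.

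Artin approximation [Ar, Corollary 2.6], over the strict henselization of $\mathbb Z_{(p)}$, gives a common étale neighbourhood. It descends to an étale $\mathbb Z$-algebra, which gives the smooth equivalence.

*Part 2.* Take $Y=\operatorname{Spec}\mathbb Z/p^e$. The surjection in Theorem A yields a map $R_C\to W_e(k)$, so $C$ lifts to $W_e(k)$. Its kernel is nilpotent, so $p$ is nilpotent in $R_C$. By faithful flatness, $p$ is nilpotent in the local ring of $\mathcal H_3$ at $[C]$.

*Part 4.* Take $Y=\operatorname{Spec}\mathbb Z[t]/(t^e)$ and $\Lambda=\mathbb C$. Then $R_C[[u]]$ has a unique minimal prime, and its localization there surjects onto a ring in which $t^{e-1}\neq0$. So the $(e-1)$-st power of the nilradical is generically nonzero. By excellence, the same holds on the unique component through $[C]$.

*Part 5.* Let $C\subset\mathbb P^3_{\mathbb C}$ be given by Theorem A, and let $S\supset C$ be a smooth surface of degree $d\gg0$. The functor of deformations of the pair $C\subset S$ is smooth over $H_C$, because $H^1(I_C(d))=0$. It is also smooth over the functor of deformations of $S\subset\mathbb P^3$ to which $\mathcal O_S(C)$ extends, because
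$$H^1(\mathcal O_S(C))\cong H^1(I_C(d-4))^\vee=0 .$$
By the Lefschetz theorem on $(1,1)$-classes, the reduction of the latter locus is the reduced Hodge locus of $[C]$. ∎

**Proposition 7.1.** *Let $X$ be a smooth complex projective threefold with $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=0$. For no curve $C\subset X$ is a power series ring over $R_C$ isomorphic to $\mathbb C[[x,y,v_1,\dots,v_b]]/(x,y)^2$.*

*Proof.* By Joyce–Song [JS, Theorem 5.4], the moduli space of simple sheaves on $X$ is locally the critical locus of a holomorphic function on a smooth space. By Lemma 3.1 this applies to $R_C$.

Suppose such an isomorphism exists. By the splitting lemma, some $f\in\mathbb C[[x,y,v]]$ with $f(0)=0$ has Jacobian ideal $(x,y)^2$. Then $f\in(x,y)^3$, so every $\partial f/\partial v_i$ lies in $(x,y)^3$. The module $(x,y)^2/(x,y)^3$ would then be generated by $\partial f/\partial x$ and $\partial f/\partial y$. But it is free of rank three over $\mathbb C[[v]]$. ∎

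Hilbert schemes of plane curves are smooth, so Theorem A fails for $n=2$. Together with Proposition 7.1, this shows that both dimension bounds in Theorem A are sharp.
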